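\documentclass[a4paper]{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\Diff}{{\rm Diff}}
\newcommand{\one}{{\bf 1}}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[]{Griess algebras of bounded central charge}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that the dimension of the weight $2$ space of a unitary vertex operator algebra is bounded by a function of the central charge alone. It follows that a unital axial algebra of Monster type $(\frac14,\frac1{32})$ generated by any number of Ising axes has dimension bounded in terms of the length of its identity, and that only finitely many Miyamoto groups occur below a given length. For strongly local vertex operator algebras we bound the dimension of every weight space. In particular, the holomorphic ones of a given central charge have only finitely many characters.
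\end{abstract}

\maketitle

keywords: axial algebras, Griess algebra, Ising vectors, conformal nets.

\section{Introduction}

The Majorana algebras of Ivanov~\cite{Iv} and the axial algebras of Monster type of Hall, Rehren and Shpectorov~\cite{HRS} have a common origin in the work of Miyamoto~\cite{Mi} on vertex operator algebras (VOAs). Let $V=\bigoplus_{n\geq 0}V_n$ be a real VOA of \textit{compact OZ-type}, that is, $\dim V_0=1$, $V_1=0$, and the invariant bilinear form of $V$ is positive definite. Then $V_2$, the \textit{Griess algebra} of $V$, is a commutative unital algebra with a Frobenius form $(\:,\:)$. For every Ising vector $e$ of $V$, the element $e/2$ is a primitive axis of Monster type $(\frac14,\frac1{32})$, which we call an \textit{Ising axis}. We scale the form so that Ising axes have length $1$, and we call an axial algebra \textit{realisable} if it is a subalgebra of such a Griess algebra generated by Ising axes.

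Sakuma~\cite{S} proved that two Ising axes generate one of the nine Norton-Sakuma algebras, hence an algebra of dimension at most $8$. Franchi, Mainardis and Shpectorov~\cite{FMS} derived this from the fusion law and primitivity alone, and showed that the bound $8$ holds for every Monster type other than $(2,\frac12)$. The theory of $2$-generated algebras is now well developed (see~\cite{MM}). For three or more generators, the determination of dimensions and Miyamoto groups has mostly proceeded one group or one configuration at a time (see~\cite{MS,GS}).

Here we show that, in the setting of Sakuma, both are controlled by a single real number, whatever the number of generators. For a realisable algebra $A$ with identity $\one_A$, set $c(A):=\frac12(\one_A,\one_A)$. When $A=V_2$, this is the central charge of $V$.

\begin{theorem}\label{axial}
For every $C>0$ there is an integer $N(C)$ such that the following hold.
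\begin{enumerate}
\item The Griess algebra of a VOA of compact OZ-type and central charge at most $C$ has dimension at most $N(C)$ and contains at most $\binom{N(C)+7}{7}$ Ising axes.
\item Every unital realisable algebra $A$ with $c(A)\leq C$ has dimension at most $N(C)$, and only finitely many groups occur as Miyamoto groups of such algebras.
\end{enumerate}
\end{theorem}

The theorem does not follow from the fusion law and the positivity of the form (Remark~\ref{matsuo}). We deduce it from a statement which involves no axes. Throughout the paper, \textit{unitary VOA} means simple unitary VOA over $\C$.

\begin{theorem}\label{two}
For every $C>0$ there is an integer $N(C)$ such that $\dim V_2\leq N(C)$ for every unitary VOA $V$ of central charge at most $C$.
\end{theorem}

No rationality, cofiniteness or symmetry is assumed. In higher weights we need the VOA to be \textit{strongly local} in the sense of Carpi, Kawahigashi, Longo and Weiner~\cite{CKLW} (see Section~\ref{prelim}). This holds for unitary lattice, affine and Virasoro VOAs, for the Moonshine module, and for every unitary VOA generated by Ising vectors. It is conjectured in~\cite{CKLW} to hold for all unitary VOAs.

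\begin{theorem}\label{all}
For every $C>0$ and every $n\geq 0$ there is an integer $N(C,n)$ such that $\dim V_n\leq N(C,n)$ for every strongly local unitary VOA $V$ of central charge at most $C$.
\end{theorem}

We give three applications. The first is a bound in terms of the number of generators. Its hypothesis is satisfied, for example, by the $196884$-dimensional algebra of the Monster.

\begin{cor}\label{generators}
Let $A$ be a unital realisable algebra generated by $n$ Ising axes, whose Miyamoto group fixes only the multiples of $\one_A$. Then $\dim A\leq N(32n)$.
\end{cor}

\begin{cor}\label{pure}
Let $X$ be a set of Ising axes in a VOA of compact OZ-type, invariant under the Miyamoto involutions of its elements. If all pairs of distinct elements of $X$ have type $3C$, or all have type $5A$, then $|X|\leq N(32)$.
\end{cor}

\begin{cor}\label{characters}
For every $c$, the strongly local, rational, $C_2$-cofinite, holomorphic unitary VOAs of central charge $c$ have only finitely many characters. For $c<72$, strong locality may be omitted.
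\end{cor}

In weight $1$ the analogue of Theorem~\ref{two} is classical: $V_1$ is a reductive Lie algebra of rank at most $c$ (compare~\cite{DM}), and the classification of simple Lie algebras bounds its dimension. Nothing similar is available for Griess algebras. Under strong symmetry assumptions, Matsuo~\cite{Ma} expressed $\dim V_2$ as a rational function of $c$. Modularity of the character gives no upper bound in general, since $\dim V_2$ is a free parameter in the character of a holomorphic VOA with $c\geq 48$. Henriques and Tener~\cite{HT} attach a unitary VOA, hence finite-dimensional weight spaces, to each individual conformal net. We are not aware of an earlier bound that is uniform over all theories of a given central charge.

The proof passes through conformal nets, which are recalled in Section~\ref{prelim}. In Section~\ref{local} we show that every quasi-primary vector, suitably smeared, can be approximately created from the vacuum by a local operator of norm at most $1$, with estimates that do not depend on the VOA. This is the main new step; a relation between fields and bounded local operators in a fixed theory goes back to Fredenhagen and J\"or{\ss}~\cite{FJ}. Thanks to these estimates, a sequence of counterexamples to Theorem~\ref{all} has a limit net, built in Section~\ref{limit}, in which infinitely many such operators survive. In Section~\ref{proofall} we contradict the theorem of Morinelli, Tanimoto and Weiner~\cite{MTW} that every conformal net is split. Theorem~\ref{two} is proved in Section~\ref{weighttwo} and the remaining statements in Section~\ref{applications}. Since we argue by compactness, we obtain no explicit value for $N(C)$.

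%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Unitary VOAs and conformal nets}\label{prelim}

Our reference for this section is~\cite{CKLW}. Scalar products are linear in the second variable.

\subsection{Unitary VOAs}
Let $V$ be a unitary VOA with vacuum $\Om$, conformal vector $\omega$ and scalar product $\la\:,\:\ra$. The spaces $V_n$ are finite-dimensional, $V_0=\C\Om$ and $\|\Om\|=1$. Let $H$ be the Hilbert space completion of $V$, let $P_n$ be the orthogonal projection onto $V_n$, and let $H^\infty$ be the space of smooth vectors for $L_0$. For $v\in V_h$ we write
$$
Y(v,z)=\sum_{n\in\Z}v_{(n)}z^{-n-1}=\sum_{n\in \Z}v_nz^{-n-h}.
$$
The commutator formula reads
\begin{equation}\label{comm}
[v_m,v_n]=\sum_{j=0}^{2h-1}\binom{m+h-1}{j}(v_{(j)}v)_{m+n}.
\end{equation}

For $h\geq1$, let $Q_h:=V_h\cap\ker L_1$ be the space of \textit{quasi-primary} vectors of weight $h$. For $n\geq 1$ we have
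\begin{equation}\label{decomp}
V_n=\bigoplus_{h=1}^nL_{-1}^{n-h}Q_h.
\end{equation}
A vector $v\in Q_h$ is \textit{Hermitian} if $v_{-n}$ is the adjoint of $v_n$ for every $n$. The Hermitian vectors are a real form of $Q_h$ and contain an orthonormal basis of $Q_h$. For $u,v\in Q_h$ we have $v_{-n}\Om=0$ if $n<h$, and
\begin{equation}\label{twopoint}
\la u_{-n}\Om,v_{-n}\Om\ra=\binom{n+h-1}{2h-1}\la u,v\ra \quad\mbox{ if } n\geq h.
\end{equation}

A homogeneous vector $v$ satisfies \textit{energy bounds} if there are constants $K,s,k$ such that
$$
\|v_nu\|\leq K(|n|+1)^s\|(L_0+1)^ku\| \quad\mbox{ for all } n\in\Z,\ u\in V.
$$
The bounds are \textit{linear} if we may take $k=1$. If $v$ satisfies energy bounds and $g$ is a smooth function on the circle $S^1$, with Fourier coefficients $\hat g(n)$, then
$$
v(g):=\sum_{n\in\Z}\hat g(n)v_n
$$
is a closable operator which leaves $H^\infty$ invariant. If $v$ is Hermitian, the adjoint of $v(g)$ agrees with $v(\bar g)$ on $H^\infty$.

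\subsection{Conformal nets}
An \textit{interval} is a non-empty, non-dense, connected open subset $I$ of $S^1$, and $I'$ is the interior of its complement. Let $\Diff$ be the group of orientation preserving diffeomorphisms of $S^1$. It is generated by the exponentials of vector fields, and also by its elements which are supported in intervals.

A \textit{conformal net} on a Hilbert space $H$ consists of von Neumann algebras $\cA(I)$, indexed by the intervals, and a strongly continuous projective unitary representation $U$ of $\Diff$, such that:
\begin{enumerate}
\item[N1] $\cA(I)\subseteq \cA(J)$ if $I\subseteq J$, and $\cA(I)$ commutes with $\cA(I')$;
\item[N2] $U(\gamma)\cA(I)U(\gamma)^*=\cA(\gamma I)$, and $U(\gamma)$ commutes with $\cA(I)$ if $\gamma$ is the identity on $I$;
\item[N3] on the M\"obius group, $U$ is a unitary representation in which the generator $L_0$ of the rotations is non-negative;
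\item[N4] the M\"obius invariant vectors are the multiples of a unit vector $\Om$, which is cyclic for the algebra generated by all the $\cA(I)$.
\end{enumerate}
In a conformal net, $\Om$ is cyclic and separating for each $\cA(I)$, and the commutant of $\cA(I)$ is $\cA(I')$ (Haag duality). In particular, $U(\gamma)\in\cA(I)$ if $\gamma$ is supported in $I$.

\begin{theorem}[\cite{MTW}]\label{split}
Let $\cA$ be a conformal net, and let $I$ and $J$ be intervals with disjoint closures. Then the map $x\otimes y\mapsto xy$ extends to a normal isomorphism from $\cA(I)\,\overline\otimes\,\cA(J)$ onto the von Neumann algebra generated by $\cA(I)$ and $\cA(J)$.
\end{theorem}

Let $V$ be a unitary VOA all of whose homogeneous vectors satisfy energy bounds. Let $\cA_V(I)$ be the smallest von Neumann algebra with which the closures of all the operators $v(g)$, with $g$ supported in $I$, are affiliated. Then $V$ is \textit{strongly local} if $\cA_V(I)$ commutes with $\cA_V(I')$ for every $I$.

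\begin{theorem}[{\cite[Chapters 6 and 8]{CKLW}}]\label{cklw}
The following hold.
\begin{enumerate}
\item If $V$ is strongly local, then $\cA_V$ is a conformal net, whose representation of $\Diff$ is obtained by integrating the Virasoro algebra of $V$.
\item The Virasoro VOAs $L(c,0)$, $c\geq1$, are strongly local, and so is the tensor product of two strongly local VOAs.
\item Vectors of weight $1$ satisfy linear energy bounds.
\item A unitary VOA generated by Hermitian quasi-primary vectors which satisfy linear energy bounds is strongly local.\footnote{In \cite[Theorem 8.3]{CKLW} this is stated for generators that are Virasoro vectors or have weight $1$. The proof, via \cite[Theorem 8.1]{CKLW}, uses only their linear energy bounds.}
\end{enumerate}
\end{theorem}

We shall also use a standard fact on von Neumann algebras.

\begin{lemma}\label{standard}
Let $\mathcal M$ be a von Neumann algebra with a cyclic and separating unit vector $\Om$. Let $w$ be a unit vector such that $|\la w,yw\ra-\la\Om,y\Om\ra|\leq\varepsilon$ for every $y$ in the unit ball of $\mathcal M$. Then there is an operator $u$ in the commutant of $\mathcal M$ with $\|u\|\leq1$ and $\|u\Om-w\|\leq\sqrt\varepsilon$.
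\end{lemma}
\begin{proof}
By~\cite[Theorem 2.5.31]{BR}, the natural cone of $\Om$ contains a vector $w'$ which defines the same state on $\mathcal M$ as $w$, and $\|w'-\Om\|^2\leq\varepsilon$. The map $yw'\mapsto yw$, $y\in\mathcal M$, extends to a partial isometry $u$ in the commutant, and $u\Om-w=u(\Om-w')$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Creating vectors by local operators}\label{local}

In this section we fix $h\geq 1$, an interval $J$, a second interval $J_0$ whose closure lies in $J$, and a non-zero real smooth function $\chi$ supported in $J_0$. We call a quantity \textit{universal} if it depends only on these data.

Let $V$ be a strongly local unitary VOA and let $v\in Q_h$ be a Hermitian unit vector. For $p\in\Z$, set
$$
g_p(\theta):=\chi(\theta)e^{-ip\theta},\qquad \xi_p:=v(g_p)\Om=\sum_{n\geq h}\hat\chi(p-n)\,v_{-n}\Om .
$$
By Equation~(\ref{twopoint}), the number
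$$
s(p):=\|\xi_p\|^2=\sum_{n\geq h}\binom{n+h-1}{2h-1}|\hat\chi(p-n)|^2
$$
is universal. Since $\hat\chi$ is rapidly decreasing, $s(-p)\to0$ as $p\to+\infty$.

\begin{lemma}\label{key}
There are universal constants $p_0$ and $K$ such that, for every $p\geq p_0$ and every $y$ in the unit ball of $\cA_V(J_0')$, we have $s(p)>0$ and
$$
\left|\frac{\la\xi_p,y\xi_p\ra}{s(p)}-\la\Om,y\Om\ra\right|\leq\frac Kp .
$$
\end{lemma}
\begin{proof}
For $p\in\Z$, define
$$
q_y(p):=\la\xi_p,y\xi_p\ra-\la\xi_{-p},y\xi_{-p}\ra .
$$
By strong locality, $y$ commutes with the closure of $v(g_p)$. Since $\bar g_p=g_{-p}$, this gives $\la\xi_p,y\xi_p\ra=\la v(g_{-p})v(g_p)\Om,y\Om\ra$, whence
\begin{equation}\label{qy}
q_y(p)=\big\la\,[v(g_{-p}),v(g_p)]\,\Om,\:y\Om\big\ra .
\end{equation}
Now $v(g_{-p})=\sum_m\hat\chi(m)v_{m+p}$ and $v(g_p)=\sum_n\hat\chi(n)v_{n-p}$. So, by Equation~(\ref{comm}),
$$
[v(g_{-p}),v(g_p)]\,\Om=\sum_{j=0}^{2h-1}\:\sum_{m,n\in\Z}\hat\chi(m)\hat\chi(n)\binom{m+p+h-1}{j}(v_{(j)}v)_{m+n}\Om,
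$$
where the sums converge absolutely by the energy bounds. The right hand side is a polynomial in $p$ of degree at most $2h-1$, with coefficients in $H$. Since $v_{(2h-1)}v=v_hv_{-h}\Om=\Om$, the coefficient of $p^{2h-1}$ is $\kappa\Om$, where
$$
\kappa:=\frac{1}{(2h-1)!}\sum_{m\in\Z}|\hat\chi(m)|^2>0
$$
is universal. By Equation~(\ref{qy}), $q_y$ is a polynomial of degree at most $2h-1$, in which the coefficient of $p^{2h-1}$ is $\kappa\la\Om,y\Om\ra$.

The other coefficients involve the vectors $v_{(j)}v$, about which we have no direct information. However, by the definition of $q_y$,
$$
|q_y(p)|\leq s(p)+s(-p)\quad\mbox{ for every } p\in\Z .
$$
Interpolating at $p=0,1,\ldots,2h-1$, we see that all the coefficients of $q_y$ are bounded by a universal constant. As $|\la\xi_{-p},y\xi_{-p}\ra|\leq s(-p)$, we obtain, for $p\geq1$,
$$
\big|\la\xi_p,y\xi_p\ra-\kappa\la\Om,y\Om\ra\,p^{2h-1}\big|\leq K_1\,p^{2h-2},
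$$
with $K_1$ universal. For $y=1$ this reads $|s(p)-\kappa p^{2h-1}|\leq K_1p^{2h-2}$. The lemma follows from these two inequalities.
\end{proof}

Fix a universal integer $p\geq\max\{p_0,16K\}$, and set
\begin{equation}\label{w}
w(v):=s(p)^{-1/2}\,v(g_p)\Om .
\end{equation}

\begin{proposition}\label{create}
There are universal square summable sequences $(t_n)_{n\geq0}$ and $(r_n)_{n\in\Z}$ of non-negative numbers such that, for every strongly local unitary VOA $V$ and every Hermitian unit vector $v\in Q_h$, the following hold.
\begin{enumerate}
\item The vector $w(v)$ has norm $1$, and $\|P_nw(v)\|=t_n$ for every $n$. If $v'\in Q_h$ is a Hermitian unit vector orthogonal to $v$, then $w(v')$ is orthogonal to $w(v)$.
\item There is an operator $x\in\cA_V(J)$ such that
$$
\|x\|\leq1,\qquad\|x\Om-w(v)\|\leq\tfrac12,\qquad\|P_mxP_n\|\leq r_{m-n}\ \mbox{ for all } m,n .
$$
\end{enumerate}
\end{proposition}
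\begin{proof}
Assertion (1) follows from Equation~(\ref{twopoint}). By Lemma~\ref{key}, we may apply Lemma~\ref{standard} to $\cA_V(J_0')$ and $w(v)$, with $\varepsilon=\frac1{16}$. By Haag duality, we get $u\in\cA_V(J_0)$ with $\|u\|\leq1$ and $\|u\Om-w(v)\|\leq\frac14$.

Let $f$ be a non-negative smooth function with $\int f(\theta)\,d\theta=1$, supported near $0$, and put $\tilde f(n):=\int f(\theta)e^{in\theta}d\theta$. We take the support of $f$ so small that the corresponding rotations map $J_0$ into $J$, and that
$$
\sum_{n\geq0}|\tilde f(n)-1|^2\,t_n^2\leq\tfrac1{16}.
$$
Such an $f$ can be chosen universally. Define
$$
x:=\int f(\theta)\,e^{i\theta L_0}ue^{-i\theta L_0}\,d\theta .
$$
Then $x\in\cA_V(J)$, $\|x\|\leq1$, and $P_mxP_n=\tilde f(m-n)P_muP_n$, so we may take $r_n:=|\tilde f(n)|$. Finally $x\Om=\tilde f(L_0)u\Om$, whence
$$
\|x\Om-w(v)\|\leq\|u\Om-w(v)\|+\|(\tilde f(L_0)-1)w(v)\|\leq\tfrac12 .\qedhere
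$$
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The limit net}\label{limit}

Let $c\geq1$, and let $V^1,V^2,\ldots$ be strongly local unitary VOAs, all of central charge $c$. We use the superscript $k$ for the objects attached to $V^k$, and we write $\cA^k$ for its net.

Fix a free ultrafilter on the positive integers, and let $\cK$ be the ultraproduct of the Hilbert spaces $H^k$. Its elements are the bounded sequences $(\xi^k)$, $\xi^k\in H^k$, modulo those whose norms tend to $0$ along the ultrafilter. Let $\cH_n\subseteq\cK$ be the ultraproduct of the spaces $V_n^k$, and let
$$
\cH:=\bigoplus_{n\geq0}\cH_n\subseteq\cK
$$
be their Hilbert space sum. Let $P_n$ be the projection of $\cH$ onto $\cH_n$. Note that $\cH_0=\C\Om$, where $\Om:=(\Om^k)$. A bounded sequence $(\xi^k)$ lies in $\cH$ whenever
\begin{equation}\label{tail}
\lim_{E\to\infty}\:\sup_k\sum_{n>E}\|P^k_n\xi^k\|^2=0 .
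\end{equation}

A bounded sequence of operators $(x^k)$, with $x^k$ acting on $H^k$, defines an operator on $\cK$. We call the sequence \textit{admissible} if this operator and its adjoint leave $\cH$ invariant. In this case, we call the restriction to $\cH$ the \textit{limit} of the sequence. The admissible sequences form a $*$-algebra, and taking limits is a $*$-homomorphism.

\begin{lemma}\label{diff}
For a suitable choice of phases, the sequence $(U^k(\gamma))$ is admissible for every $\gamma\in\Diff$. The limits $U(\gamma)$ form a strongly continuous projective unitary representation of $\Diff$ on $\cH$. It restricts to a unitary representation of the M\"obius group, in which the rotation by $\theta$ acts on $\cH_n$ as $e^{in\theta}$.
\end{lemma}
\begin{proof}
For every integer $j\geq0$, let $L(c,j)$ be the irreducible Virasoro module of central charge $c$ and lowest weight $j$. It is unitary, as $c\geq1$; let $E_j$ be its completion. The module $\bigoplus_jL(c,j)$ integrates to a strongly continuous projective unitary representation of $\Diff$ on $\bigoplus_jE_j$ (see~\cite[Chapter~3]{CKLW}), which is a true representation on the M\"obius group. The exponential of a real vector field is represented by the exponential of the corresponding smeared Virasoro field, which preserves each $E_j$. As exponentials generate $\Diff$, every $\gamma$ is represented by an operator of the form $\bigoplus_jU_j(\gamma)$.

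By unitarity, $H^k=\bigoplus_jE_j\otimes M_j^k$, where $M^k_j$ is the space of primary vectors of weight $j$ in $V^k$. We may take $U^k(\gamma)=\bigoplus_jU_j(\gamma)\otimes1$, since this holds for exponentials. Let $M_j$ be the ultraproduct of the spaces $M_j^k$. We have
$$
V_n^k=\bigoplus_{j\leq n}L(c,j)_n\otimes M_j^k,
$$
where the spaces $L(c,j)_n$ are finite-dimensional and independent of $k$. Hence $\cH=\bigoplus_jE_j\otimes M_j$. The sequence $(U^k(\gamma))$ acts on this space as $\bigoplus_jU_j(\gamma)\otimes1$, and all the assertions follow.
\end{proof}

\begin{proposition}\label{net}
Let $J$ be an interval. For each $i\geq 1$, let $x_i$ be the limit of an admissible sequence $(x_i^k)_k$ with $x_i^k\in\cA^k(J)$. Then there are a separable closed subspace $H$ of $\cH$, containing $\Om$ and invariant under all the $U(\gamma)$ and all the $x_i$, and a conformal net $\cB$ on $H$, with representation $U_{|H}$, such that ${x_i}_{|H}\in\cB(J)$ for every $i$.
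\end{proposition}
\begin{proof}
For an interval $I$, let $\tilde\cB(I)$ be the von Neumann algebra on $\cH$ generated by the operators
\begin{enumerate}
\item[-] $U(\gamma)$, with $\gamma$ supported in $I$;
\item[-] $U(\gamma)x_iU(\gamma)^*$, with $i\geq1$ and $\gamma J\subseteq I$.
\end{enumerate}
By construction, $\tilde\cB(I)$ increases with $I$, and $U(\gamma)\tilde\cB(I)U(\gamma)^*=\tilde\cB(\gamma I)$. Each generator of $\tilde\cB(I)$ is the limit of an admissible sequence whose $k$-th term lies in $\cA^k(I)$. Therefore the commutation properties in N1 and N2 pass from the nets $\cA^k$ to $\tilde\cB$.

Let $H$ be the closed cyclic subspace of $\Om$ under the algebra generated by all the $\tilde\cB(I)$. This algebra contains every $U(\gamma)$, since $\Diff$ is generated by elements supported in intervals. Thus $H$ is the closed span of the vectors
$$
U(\gamma_0)z_1U(\gamma_1)\cdots z_rU(\gamma_r)\Om,
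$$
where each $z_l$ is some $x_i$ or $x_i^*$. As $\Diff$ is separable and $U$ is strongly continuous, $H$ is separable. The restrictions $\cB(I)$ of the algebras $\tilde\cB(I)$ to $H$ satisfy N1 and N2. They satisfy N3 and N4 by Lemma~\ref{diff}, the equality $\cH_0=\C\Om$ and the definition of $H$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem~\ref{all}}\label{proofall}

That the split property implies a form of compactness is a well known principle (see~\cite{BDL}). We need the following version.

\begin{lemma}\label{compact}
Let $\cB$ be a conformal net, let $P_n$ be the projection onto $\ker(L_0-n)$, and let $J$ be an interval of length less than $\pi$. If $(y_i)$ is a bounded sequence in $\cB(J)$ converging weakly to $0$, then $\|P_ny_i\Om\|\to0$ for every $n$.
\end{lemma}
\begin{proof}
Consider the uniformly bounded functions
$$
F_i(\theta):=\la\Om,\,y_i^*\,e^{i\theta L_0}y_ie^{-i\theta L_0}\,\Om\ra=\sum_{n\geq0}\|P_ny_i\Om\|^2e^{in\theta}.
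$$
For $\theta$ in an open arc around $\pi$, the interval $J$ and its rotate $J_\theta$ have disjoint closures. Fix such a $\theta$. By Theorem~\ref{split}, there is a normal state $\varphi$ on $\cB(J)\,\overline\otimes\,\cB(J_\theta)$ such that
$$
F_i(\theta)=\varphi\big(y_i^*\otimes e^{i\theta L_0}y_ie^{-i\theta L_0}\big).
$$
Now $\varphi$ is a norm limit of finite sums of products $\varphi_1\otimes\varphi_2$ of normal functionals, and $\varphi_1(y_i^*)\to0$ for every normal $\varphi_1$. Hence $F_i(\theta)\to0$.

Let $F$ be a weak$^*$ limit point of $(F_i)$ in $L^\infty(S^1)$. Its negative Fourier coefficients are zero and, by dominated convergence, $F$ vanishes almost everywhere on an arc. By the theorem of F.\ and M.\ Riesz, $F=0$. So $F_i\to0$ in the weak$^*$ topology, and each Fourier coefficient of $F_i$ tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{all}]
Suppose that the statement fails for some $C$ and $n$. If $V$ has central charge $c_V\leq C$, then $V\otimes L(C+1-c_V,0)$ has central charge $C+1$, contains $V$, and is strongly local by Theorem~\ref{cklw}(2). So, by Equation~(\ref{decomp}), there are an integer $h\geq 1$ and strongly local unitary VOAs $V^1,V^2,\ldots$, all of central charge $C+1$, such that $\dim Q^k_h\geq k$. We use the notation of Section~\ref{limit} for this sequence.

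Fix an interval $J$ of length less than $\pi$. Choose orthonormal Hermitian vectors $v^k_1,\ldots,v^k_k$ in $Q_h^k$. For $i\leq k$, let $w_i^k:=w(v^k_i)$ be as in Equation~(\ref{w}), and let $x_i^k\in\cA^k(J)$ be the operator given by Proposition~\ref{create}(2). For $i>k$, set $w_i^k:=0$ and $x_i^k:=0$.

By Proposition~\ref{create}(1) and criterion~(\ref{tail}), the vectors $w_i:=(w_i^k)_k$ lie in $\cH$. They are orthonormal, and $\|P_mw_i\|=t_m$ for all $i$ and $m$. For $\xi\in V_l^k$ we have
$$
\sum_{m>E}\|P^k_mx_i^k\xi\|^2\leq\|\xi\|^2\sum_{m>E}r_{m-l}^2,
$$
and the same holds for the adjoint of $x_i^k$, with $r_{l-m}$ in place of $r_{m-l}$. So, by~(\ref{tail}) again, $(x_i^k)_k$ is admissible. Its limit $x_i$ satisfies $\|x_i\|\leq1$ and $\|x_i\Om-w_i\|\leq\frac12$, whence
\begin{equation}\label{half}
|\la x_i\Om,w_i\ra|\geq\tfrac12\quad\mbox{ for every } i .
\end{equation}

Let $H$ and $\cB$ be as in Proposition~\ref{net}. Since $H$ is separable, after passing to a subsequence we may assume that ${x_i}_{|H}$ converges weakly to some $x\in\cB(J)$. Set $y_i:={x_i}_{|H}-x$. For every $E$ we have
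$$
|\la x_i\Om,w_i\ra|\leq|\la x\Om,w_i\ra|+\sum_{m\leq E}\|P_my_i\Om\|+2\Big(\sum_{m>E}t_m^2\Big)^{1/2}.
$$
Choose $E$ so that the last term is less than $\frac14$. As $i\to\infty$, the first term tends to $0$ because the $w_i$ are orthonormal, and the second tends to $0$ by Lemma~\ref{compact}. This contradicts~(\ref{half}).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Vectors of weight two}\label{weighttwo}

In order to remove strong locality in weight $2$, we need linear energy bounds for all quasi-primary vectors of this weight. Bounds of this kind, and the idea of extracting them from commutators, appear in the work of Carpi, Tanimoto and Weiner~\cite{CTW}. We include a direct proof of the statement we use.

\begin{proposition}\label{linear}
In a unitary VOA, every Hermitian vector of $Q_2$ satisfies linear energy bounds.
\end{proposition}
\begin{proof}
Let $Q$ be the real space of Hermitian vectors of $Q_2$. For $a\in Q$, set $a^2:=a_{(1)}a$. By skew-symmetry, $a_{(2)}a=0$ and $a_{(0)}a=\frac12L_{-1}a^2$. It follows that $a^2\in Q$ and, by Equation~(\ref{comm}),
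\begin{equation}\label{amam}
[a_m,a_{-m}]=m\,(a^2)_0+\frac{m^3-m}{6}\|a\|^2 .
\end{equation}
Since $a$ is quasi-primary, we also have
\begin{equation}\label{mob}
[L_m,a_n]=(m-n)a_{m+n}\quad\mbox{ for } m\in\{-1,0,1\}.
\end{equation}

As $Q$ is finite-dimensional, there is $M>0$ such that $\|a^2\|\leq M\|a\|^2$ on $Q$. Write $\|T\|_n$ for the norm of the restriction of an operator $T$ to $V_n$ (zero if $n<0$), and set
$$
\beta_n:=\max\{\|a_0\|_n\:|\:a\in Q,\ \|a\|=1\}.
$$
Note that $\beta_0=0$. From now on, $a$ is a unit vector of $Q$. For $m\geq1$ we have $\|a_m\|_n=\|a_{-m}\|_{n-m}$, so Equation~(\ref{amam}) gives
\begin{equation}\label{recursion}
\|a_{-m}\|_n^2\leq\|a_{-m}\|^2_{n-m}+mM\beta_n+\frac{m^3-m}6 .
\end{equation}
In particular,
\begin{equation}\label{aone}
\|a_{-1}\|_n^2\leq M(\beta_1+\cdots+\beta_n).
\end{equation}
In the same way, $[L_1,L_{-1}]=2L_0$ gives $\|L_{\pm1}\|_n\leq n+1$.
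\medskip

{\bf Claim 1.} {\it We have $\beta_n\leq Mn(n+1)^2$ for every $n$.}
\medskip

Let $B:=\max\{\beta_0,\ldots,\beta_n\}$. Since $2a_0=L_1a_{-1}-a_{-1}L_1$, Equation~(\ref{aone}) gives $\beta_j\leq(n+1)\sqrt{MnB}$ for every $j\leq n$. Hence $B\leq Mn(n+1)^2$.
\medskip

{\bf Claim 2.} {\it We have $\beta_n\leq144Mn$ for every $n$.}
\medskip

Fix $\varepsilon>0$. By Claim 1, the number
$$
b:=\sup_{j\geq1}\frac{\beta_j}{j+\varepsilon j^3}
$$
is finite, and Equation~(\ref{aone}) gives
\begin{equation}\label{eps}
\|a_{-1}\|_j\leq\sqrt{Mb}\,(j+\sqrt\varepsilon\,j^2).
\end{equation}
Set $D:=\frac12(L_{-1}-L_1)$ and $T:=\frac12(a_1+a_{-1})$. The unitary operators $e^{tD}$ belong to the representation of the M\"obius group and preserve $H^\infty$. By Claim 1 and Equation~(\ref{eps}), $a_0$ and $T$ act continuously on $H^\infty$. By Equation~(\ref{mob}), $[a_0,D]=T$ and $[T,D]=a_0$. Hence, on $H^\infty$,
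$$
e^{-D}Te^{D}=(\cosh1)\,T+(\sinh1)\,a_0,
$$
and likewise
$$
e^{-D}L_0e^{D}=(\cosh1)\,L_0+(\sinh1)\,\tfrac12(L_1+L_{-1}).
$$

Let $n\geq1$, let $v\in V_n$ be a unit vector, and set $u:=e^Dv$. The first formula gives $\la u,Tu\ra=(\sinh1)\la v,a_0v\ra$. The second gives
$$
\|L_0u\|\leq n\cosh1+(n+1)\sinh1\leq4n .
$$
Since $\sinh1>1$, Equation~(\ref{eps}) yields
\begin{align*}
|\la v,a_0v\ra|&\leq|\la u,a_{-1}u\ra|\leq\sum_{j\geq0}\|a_{-1}\|_j\,\frac{\|P_ju\|^2+\|P_{j+1}u\|^2}{2}\\
&\leq\sqrt{Mb}\:\la u,(L_0+\sqrt\varepsilon L_0^2)u\ra\\
&\leq\sqrt{Mb}\,(4n+16\sqrt\varepsilon\,n^2)\leq12\sqrt{Mb}\,(n+\varepsilon n^3).
\end{align*}
As $a_0$ is self-adjoint on $V_n$, it follows that $b\leq12\sqrt{Mb}$, that is, $b\leq144M$. Letting $\varepsilon\to0$, we get Claim 2.
\medskip

By Claim 2 and Equation~(\ref{recursion}), for every $m\geq1$ we have
$$
\|a_{\pm m}\|_n^2\leq(n+1)(144M^2mn+m^3).
$$
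Together with Claim 2, this gives $\|a_m\|_n\leq K(|m|+1)^{3/2}(n+1)$ for all $m\in\Z$ and $n\geq 0$, with $K$ depending only on $M$. The result follows, since $a_m$ maps distinct weight spaces into orthogonal ones.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{two}]
Let $W$ be the vertex subalgebra of $V$ generated by the Hermitian vectors of $Q_1$ and $Q_2$. It contains $\omega$, and it is a unitary VOA with the same central charge as $V$. By Equation~(\ref{decomp}), $W_2=V_2$. By Proposition~\ref{linear} and Theorem~\ref{cklw}(3),(4), $W$ is strongly local. So we may take $N(C):=N(C,2)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{characters}]
By Zhu's theorem~\cite{Z}, the character of such a VOA is a linear combination of the functions $j^{c/24-r}$, with $r$ an integer and $0\leq r\leq c/24$, where $j$ is the elliptic modular function (see~\cite{Ho}). It is therefore determined by the integers $\dim V_n$ with $n\leq c/24$, which are bounded by Theorem~\ref{all}. If $c<72$, only $n\leq2$ occurs. Since $\dim V_1\leq\dim V_2$ by Equation~(\ref{decomp}), Theorem~\ref{two} suffices in this case.
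\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Axial algebras of Monster type $(\frac14,\frac1{32})$}\label{applications}

In this section $V$ is a real VOA of compact OZ-type, so its complexification is a unitary VOA. The product and the Frobenius form of $V_2$ are
$$
uv:=u_{(1)}v\quad\mbox{ and }\quad(u,v):=16\la u,v\ra,
$$
and the identity is $\omega/2$. We denote by $\tau_a$ the Miyamoto involution of an Ising axis $a$. It is an automorphism of $V$, and it preserves every subalgebra of $V_2$ which contains $a$. By the Norton-Sakuma Theorem~\cite{S,IPSS,FMS}, two distinct Ising axes $a$ and $b$ have one of the following types and inner products:
$$
\begin{array}{|c||c|c|c|c|c|c|c|c|}
\hline
\mbox{type}&2A&2B&3A&3C&4A&4B&5A&6A\\
\hline
256\,(a,b)&32&0&13&4&8&4&6&5\\
\hline
\end{array}
$$
Moreover, $\tau_a$ fixes $b$ precisely in the types $2A$ and $2B$.

The next result may be viewed as a quantitative form of primitivity, valid for all idempotents.

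\begin{proposition}\label{idempotent}
Let $z$ be an idempotent of $V_2$ with $(z,z)\leq2C$. Then the space $\{u\in V_2\:|\:zu=u\}$ has dimension at most $N(C)$.
\end{proposition}
\begin{proof}
The vector $\eta:=2z$ is a Virasoro vector of central charge $2\la\eta,\eta\ra=\frac12(z,z)\leq C$. Let $L_n'$ be the modes of the Virasoro vector $\omega-\eta$. By~\cite{FZ}, $W:=\ker L'_{-1}$ is a VOA with conformal vector $\eta$ and with the grading induced from $V$. It is again of compact OZ-type. If $u\in V_2$ and $zu=u$, then $L_0'u=0$ and $L'_1u\in V_1=0$, whence
$$
\|L'_{-1}u\|^2=\|L'_1u\|^2+2\la u,L'_0u\ra=0 .
$$
So $u\in W_2$, and the result follows from Theorem~\ref{two}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{axial}]
The bound on the dimension in (1) is Theorem~\ref{two}. To count the axes we use the polynomial method of~\cite{DGS}. Let $\Lambda$ be the set of the seven values of $(a,b)$ in the above table. For an Ising axis $a$, the polynomial function
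$$
u\mapsto\prod_{\lambda\in\Lambda}\big((a,u)-\lambda\big)
$$
vanishes at every Ising axis other than $a$, and not at $a$. These functions are therefore linearly independent. On a space of dimension $d$, the polynomial functions of degree at most $7$ form a space of dimension $\binom{d+7}{7}$, and (1) follows.

For (2), apply Proposition~\ref{idempotent} with $z=\one_A$ to get $\dim A\leq N(C)$. By the above argument, applied in $A$, there are at most $\binom{N(C)+7}{7}$ Ising axes in $A$. The Miyamoto group permutes them, and it does so faithfully because they generate $A$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{generators}]
Let $a_1,\ldots,a_n$ be the generating axes, let $Y$ be the (finite) orbit of $a_1$ under the Miyamoto group, and let $m$ be the average of the elements of $Y$. By hypothesis, $m=\lambda\one_A$ for some $\lambda\in\R$. Every axis $a$ of $A$ satisfies $(a,\one_A)=(a,a)=1$. Hence $(m,\one_A)=1$, and so
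$$
(a_i,m)=\lambda=\frac1{2c(A)}\quad\mbox{ for every } i .
$$
If $|Y|=1$, then $\lambda=1$. Otherwise, every element of $Y$ is moved by one of the $\tau_{a_i}$, so some $\tau_{a_i}$ moves at least $|Y|/n$ elements of $Y$. By the table, these have inner product at least $\frac1{64}$ with $a_i$, and all the other inner products are non-negative. In both cases $\lambda\geq\frac1{64n}$, that is, $c(A)\leq32n$. Now apply Theorem~\ref{axial}(2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{pure}]
By Theorem~\ref{axial}(1), $X$ is finite. Let $t:=\frac1{64}$ in the case $3C$ and $t:=\frac3{128}$ in the case $5A$. The Gram matrix of $X$ has entries $1$ on the diagonal and $t$ elsewhere, so $X$ is linearly independent.

Fix $a_0\in X$. The set $X\setminus\{a_0\}$ is partitioned by the Norton-Sakuma subalgebras generated by $a_0$ and one further element of $X$. With the usual notation for their axes, the multiplication tables in~\cite{IPSS} give
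$$
a_0(a_1+a_{-1})=2t\,a_0\quad\mbox{ and }\quad a_0(a_1+a_{-1}+a_2+a_{-2})=4t\,a_0
$$
in the types $3C$ and $5A$, respectively. Therefore the element
$$
z:=\frac1{1+t(|X|-1)}\sum_{a\in X}a
$$
satisfies $za=a$ for every $a\in X$. In particular $z$ is an idempotent, and
$$
(z,z)=\frac{|X|}{1+t(|X|-1)}<\frac1t\leq64 .
$$
By Proposition~\ref{idempotent}, $|X|\leq N(32)$.
\end{proof}

\begin{remark}\label{matsuo}
{\rm Let $A_r$ be the real Matsuo algebra of the group $3^r{:}2$, with parameter $\frac1{32}$ (see~\cite{HRS1}). It is a primitive axial algebra of Monster type $(\frac14,\frac1{32})$ and dimension $3^r$, with a basis of axes any two of which have type $3C$. Its Frobenius form is positive definite and, by the above computation, it has an identity of squared length less than $64$. So Theorem~\ref{axial}(2) is false without realisability. The algebra $A_2$ is realisable, by a construction of Chen and Lam~\cite{CL}, while only finitely many of the $A_r$ are.}
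\end{remark}

\bigskip
\noindent {\bf Question 1.}
{\it Can $N(C)$ be taken to be a polynomial in $C$?}

\noindent {\bf Question 2.}
{\it Does a bound as in Corollary~\ref{generators} hold with no assumption on the fixed vectors of the Miyamoto group?}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
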